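# Stability of Minkowski space for the Einstein–Klein–Gordon system, uniformly in the mass

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the global nonlinear stability of Minkowski space for the Einstein equations coupled to any number of scalar fields with arbitrary masses in $[0,\infty)$. The smallness threshold and all constants are independent of the masses. The data are small in a weighted $H^9\times H^8$ norm, and the metric perturbation may decay more slowly than $1/r$. The massless limit follows, globally in spacetime.

## 1. Results

Let $\phi$ take values in $\mathbb R^d$ and let $m=\operatorname{diag}(m_1,\dots,m_d)$, with $m_i\ge0$. We study
$$
\mathrm{Ric}-\tfrac12Rg=d\phi\otimes d\phi-\tfrac12\big(g^{-1}(d\phi,d\phi)+|m\phi|^2\big)g,\qquad \Box_g\phi=m^2\phi. \tag{1}
$$

### Previous results

For one field of fixed positive mass, LeFloch and Ma [LM1] proved stability for data that are Schwarzschild outside a compact set. Wang [W] developed a geometric approach for that class.

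The best results for unrestricted data are due to Ionescu and Pausader [IP] and to LeFloch and Ma [LM2]. They require weighted $H^{N+1}\times H^N$ smallness with $N=200$ and $N=20$, respectively; see the comparison in [S]. Both fix a positive mass. The massless theorem of Lindblad and Rodnianski [LR] commutes with the scaling field, which is unavailable for $m\ne0$.

The vanishing-mass problem was raised by LeFloch and treated for model systems by Dong [D]. In the opposite regime, [LM3] obtains estimates for $f(R)$ gravity that are uniform for large effective mass. I know of no previous result for (1) that is uniform as $m\to0$.

### The theorem

Write $e$ and $g_0$ for the Euclidean and Minkowski metrics, and set
$$
\|f\|_{N,a;m}=\sum_{i+|\alpha|\le N}\|\langle x\rangle^{a+i+|\alpha|}m^i\nabla^\alpha f\|_{L^2(\mathbb R^3)}.
$$

**Theorem 1.** For every sufficiently small $\delta>0$ there are $\epsilon_0,C>0$, depending **only on $\delta$**, with the following property. Put $\eta=\delta^3$ and let $d,m$ be arbitrary. Suppose that smooth data $(\bar g,\bar k,\phi_0,\phi_1)$ on $\mathbb R^3$ satisfy the constraints and
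$$
\|\bar g-e\|_{9,-\frac12-\eta;0}+\|\bar k\|_{8,\frac12-\eta;0}
+\|\phi_0\|_{9,-\frac12-\eta;m}+\|\phi_1\|_{8,\frac12-\eta;m}\le\epsilon\le\epsilon_0 .
$$
Then (1) has a smooth, causally geodesically complete solution with these data, in wave coordinates on $\mathbb R^{1+3}$. With $R_\pm=1+\big||t|\pm|x|\big|$,
$$
\begin{aligned}
|g-g_0|+R_-|\partial g|+|\phi|&\le C\epsilon R_+^{-1+20\delta},\\
R_+R_-^{1/2}|\partial\phi|+R_+^{3/2}|m\phi|&\le C\epsilon(R_+/R_-)^\delta .
\end{aligned}\tag{2}
$$
If a sequence of such data converges in $C^\infty_{\rm loc}$ and the masses converge, possibly to zero, then the solutions and their first derivatives converge uniformly on $\mathbb R^{1+3}$.

### What is new

1. One threshold works for all masses, including mixtures of massless, light and heavy fields.
2. The regularity index for unrestricted data drops from $N=20$ to $N=8$. No Schwarzschild expansion or reference metric is assumed.
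3. At fixed mass $1$, the theorem covers data of arbitrarily large curvature.

For the third point, choose a small nonzero $f\in C_c^\infty$ and put $\Omega=1+(-8\Delta)^{-1}f^2$. The data $(\Omega^4e,0,0,\Omega^{-5/2}f)$ satisfy the constraints and the hypothesis for every $m\in[0,1]$. Replacing $(t,x)$ by $(t,x)/m$ turns the solution of mass $m>0$ into a complete solution of mass $1$. Its initial curvature and energy density are of order $m^{-2}$. For small $m$, these data lie outside the small-data classes of [IP, LM2].

Theorem 1 does not contain those two results. At fixed mass, [IP] allows slower decay of $\phi$ and gives precise asymptotics, while [LM2] allows general potentials and more slowly decaying reference metrics.

### Method and credits

We use the weak null structure of [LR], Lie derivatives as in [LT], ghost weights [A], and component-dependent weighted multipliers in the spirit of [HV]. The pointwise argument follows the ODE method of Klainerman [Kl] and the wave estimate and hierarchy of [LM1].

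That ODE method needs a bound on undifferentiated $\phi$. Taking it from the energy costs $1/m$. We instead obtain a uniform bound (Lemma 8) by combining Katayama's divergence decomposition [Ka] with a trace inequality. A scaling-type *multiplier* for the metric lets us close the estimates without the $t^{1/2}$ growth of the top-order scalar energy allowed in [LM1].

## 2. Set-up

Put $\sigma=\delta^2$, so that $\eta\ll\sigma\ll\delta$. By time reversal it suffices to treat the future. We place the data at $t=t_0$, a large constant fixed in Lemma 2. Implicit constants depend only on $\delta$. Norms of tensors are Euclidean norms of Cartesian components.

### Equations

Define
$$
G=\sqrt{-\det g}\,g^{-1}=g_0^{-1}+H,\qquad 1+n=\sqrt{-\det G},\qquad P=G^{\mu\nu}\partial_\mu\partial_\nu,
$$
and $\Box=-\partial_t^2+\Delta$. In wave coordinates, (1) takes the Landau–Lifshitz form [B, §2]
$$
\begin{gathered}
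\partial_\mu H^{\mu\nu}=0,\qquad PH=\mathcal N,\qquad P\phi=(1+n)m^2\phi,\\
\mathcal N=2Gd\phi\otimes Gd\phi-\big(G(d\phi,d\phi)+(1+n)|m\phi|^2\big)G+\Lambda .
\end{gathered}\tag{3}
$$
Here $\Lambda$ is a linear combination of contractions of $\partial H\otimes\partial H$ with $G$ and $G^{-1}$. We need nothing more about it.

Choose unit lapse and zero shift initially. We use the standard local theory [CB]: existence, uniqueness, propagation of the gauge, and smooth continuation across a spacelike boundary while the solution stays bounded in $C^2$ and $H$ stays small.

Adopt the convention $mH=0$. Solving (3) for time derivatives and using weighted Sobolev embedding gives
$$
\sum_{i+|\alpha|\le9}\|\langle x\rangle^{i+|\alpha|-\frac12-\eta}m^i\partial^\alpha(H,\phi)\|_{L^2(t=t_0)}\lesssim\epsilon. \tag{4}
$$
This is uniform in $m$ because each factor $m$ counts as one derivative.

### Weights

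Let $u=t-r$ and $v=t+r$. Fix a smooth $\hat U\ge\frac12$ with $|\hat U'|\le1$ and $\hat U(\xi)=|\xi|$ for $|\xi|\ge1$. Define
$$
U=v^\eta\hat U(uv^{-\eta}),\qquad \theta=(U/v)^{1/2},\qquad s=(Uv)^{1/2},\qquad \rho=\tfrac12(v+U),
$$
$$
\kappa=\exp\Big(\frac1{1-\eta}\int_1^{uv^{-\eta}}\frac{d\xi}{\hat U(\xi)}\Big),\qquad y=\max(1,\kappa),\qquad z=\min(1,\kappa),
$$
$$
\tau=v^{1+\eta}\kappa^{1-\eta},\qquad \lambda=\theta^{-\sigma}y^\delta,\qquad w=z^\eta/\lambda .
$$
The functions $z,\theta,1/y$ are at most $1$. They vanish at spatial, null and timelike infinity, respectively.

Put $\eta'=2\eta/(1-\eta)$. In the *interior* $\{u\ge v^\eta\}$,
$$U=u,\qquad \rho=t,\qquad z=1,\qquad y=u\theta^{\eta'},\qquad \tau=s^2=t^2-r^2.$$
We call $\{|u|\le v^\eta\}$ the *collar*. Everywhere,
$$
\begin{gathered}
U\approx v^\eta+|u|\approx\theta^{-\eta'}y/z,\qquad \theta^2\approx\big(y/(zv)\big)^{1-\eta},\\
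Uz/y\lesssim\lambda\lesssim v^\delta,\qquad v^\eta\lesssim\lambda z^{-\eta},\qquad
(1-\eta)\,d\log\kappa=\frac{du}U-\eta\frac uU\frac{dv}v .
\end{gathered}\tag{5}
$$

Thus $d\tau$ is timelike for $g_0$, and $\tau\gtrsim v^{2\eta}$. The domain
$$D_T=\{t\ge t_0,\ \tau\le T\}$$
is compact and contains the Minkowski past, in $t\geq t_0$, of each of its points. Also $\tau(t_0,r)$ is eventually increasing in $r$. Hence, for $\tau$ at least some $T_0$, the level set $\Sigma_\tau$ is a radial graph of slope less than $1$ over a ball. We give it the measure $dx$. For $T\ge T_0$, set
$$
\|F\|=\|v^{-1/2}F\|_{L^2(D_T)},\qquad
\mathcal E(F)=\|F\|+\sup_{T_0\le\tau\le T}\|\theta F\|_{L^2(\Sigma_\tau)}.
$$

Call $p=\theta^az^{-b}y^{-c}$ *admissible* if $\sigma\le a\le c\le1$ and $-\eta\le b\le10$. By (5), $p^2\approx W:=(y/(zv))^{a(1-\eta)}z^{-2b}y^{-2c}$, and
$$
\nu:=-d\log W=a_1\frac{du}U+a_2\frac{dv}v,\qquad \frac\sigma2\le a_1,a_2\le30. \tag{6}
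$$

### Derivatives and tensors

Let $Z$ range over the Lorentz fields: the rotations and the boosts $L_a=x^a\partial_t+t\partial_a$. Let $\hat\nabla$ be the gradient tangent to the spheres, and put $\bar\partial=(\partial_v,\hat\nabla)$. With $\omega=x/r$, we have $\omega^aL_a=v\partial_v-u\partial_u$. Consequently
$$
|df|_\theta:=|\partial f|+\theta^{-1}|\bar\partial f|\approx|\partial f|+s^{-1}\sum_Z|Zf|.
$$
Set
$$|\mathcal Df|=|df|_\theta+U^{-1}|f|,\qquad |\mathcal D_mf|=|df|_\theta+\theta^{-1}|mf|.$$

For a symmetric contravariant tensor $B$, put $[B]=|B\,du|+\theta|B|$. Lower indices with $g_0$, so that the position covector is $x^\flat=-\frac12(v\,du+u\,dv)$. Since $df=f_u\,du+O(|\bar\partial f|)$,
$$
|B\,df|\lesssim[B]\,|df|_\theta,\qquad v[B]\approx|Bx^\flat|+v\theta|B|, \tag{7}
$$
$$
\operatorname{div}B=0\quad\Longrightarrow\quad|\partial_u(B\,du)|+[\partial B]\lesssim\theta|dB|_\theta. \tag{8}
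$$

The good components of $B$ are $\Pi B=(\rho^{-2}B(Z^\flat,Z'^\flat))_{Z,Z'}$. The coefficients $\pi$ of $\Pi$ are quadratic forms in $x^\mu/\rho$. They satisfy
$$
|\partial\pi|\lesssim v^{-1},\qquad|\partial_v\pi|\lesssim\theta^2v^{-1},\qquad|\partial^2\pi|\lesssim s^{-2},\qquad|\Box\pi|\lesssim v^{-2}.
$$
Expanding $2G(d\pi,dB)+(P\pi)B$ therefore gives
$$
v\,|P\Pi B-\Pi PB|\lesssim\theta|\mathcal DB|\qquad\text{if }|H|\le\theta. \tag{9}
$$

A *word* $I$ is a string of letters $Z,\partial_\mu,m$. We write $f_I$ for the result of applying it to $f$, using Lie derivatives on tensors. These commute with the flat gradient, divergence and $\Box$. In particular, $\operatorname{div}H_I=0$.

Let $k(I)$ count the Lorentz letters and $j(I)$ the other letters. Put $\lambda_I=\lambda^{k(I)}z^{j(I)}$. For the complementary subwords in Leibniz's rule, $\lambda_I=\lambda_J\lambda_K$. Define
$$
(A_N,A'_N,\Phi_N)=\sum_{|I|\le N}\lambda_I^{-1}\big(|\mathcal DH_I|,\ |\mathcal D\Pi H_I|,\ |\mathcal D_m\phi_I|\big),
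$$
$$
E_N=w\big(\theta^{4\sigma}U^{1/2}A_N+U^{1/2}A_N'+z^{-1/2}\Phi_N\big).
$$
Then $A'_N\lesssim A_N$, and (4) gives $\|E_8\|_{L^2(t=t_0)}\lesssim\epsilon$.

## 3. Linear estimates

**Lemma 2 (energy).** There are $t_0$ and $\epsilon_2>0$, depending only on $\delta$, such that the following holds. Suppose that $\operatorname{div}H=0$ and
$$
[H]+\sum_Z[\mathcal L_ZH]+U[\partial H]\le\epsilon_2\theta^2\quad\text{on }D_T. \tag{10}
$$
Then, for admissible $p$,
$$
\mathcal E(p\mathcal D_mf)\lesssim\|p\mathcal D_mf\|_{L^2(t=t_0)}+\|pv(P-(1+n)m^2)f\|, \tag{11}
$$
$$
\mathcal E(pU^{1/2}\mathcal Df)\lesssim\|pU^{1/2}\mathcal Df\|_{L^2(t=t_0)}+\|pU^{1/2}vPf\|. \tag{12}
$$

*Proof.* For a symmetric tensor $\mathsf A$, a function $\mathsf B$ and a vector field $X$, the current
$$\mathcal J=(X\Psi)\mathsf A\,d\Psi-\tfrac12\big(\mathsf A(d\Psi,d\Psi)+\mathsf B\Psi^2\big)X$$
satisfies
$$
\begin{aligned}
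\operatorname{div}\mathcal J&=\big(\operatorname{div}(\mathsf A\,d\Psi)-\mathsf B\Psi\big)X\Psi+\mathcal K,\\
\mathcal K&=-\tfrac12\big(\mathcal L_X\mathsf A+(\operatorname{div}X)\mathsf A\big)(d\Psi,d\Psi)-\tfrac12\operatorname{div}(\mathsf BX)\Psi^2 .
\end{aligned}
$$
We integrate $\operatorname{div}(W\mathcal J)=W(\operatorname{div}\mathcal J-\mathcal J(\nu))$ over $D_\tau$. The flux density on $\Sigma_\tau$ is comparable to $-WU\mathcal J(d\log\tau)$. Note that $d\log\tau$ also has the form (6).

*Proof of (11).* For each component take $\Psi=f$, $\mathsf A=G$, $\mathsf B=(1+n)m^2$ and $X=\partial_t$, and sum. When $H=0$,
$$
-\mathcal J(du)=2|f_v|^2+\tfrac12(|\hat\nabla f|^2+|mf|^2),
$$
and the same holds with $u,v$ interchanged. Thus $-\mathcal J(\nu)\approx v^{-1}|\mathcal D_mf|^2$. By (7), the contributions of $H$ to $\mathcal J(\nu)$ and $\mathcal K$ are
$$O\big((U^{-1}[H]+[\partial H])|\mathcal D_mf|^2\big).$$
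So, for small $\epsilon_2$,
$$
-\mathcal J(\nu)\approx\mathcal K-\mathcal J(\nu)\approx v^{-1}|\mathcal D_mf|^2. \tag{13}
$$
Cauchy–Schwarz on the source term gives (11).

*Proof of (12).* For a small constant $\gamma>0$, take
$$
\Psi=\rho f,\qquad X=v\partial_v+U\partial_u,\qquad\mathsf A=\rho^{-2}G,\qquad\mathsf B=\rho^{-2}(V+\gamma s^{-2}),
$$
where $V=-\rho\Box\rho^{-1}$. These are smooth at the axis. Put
$$
Q=\rho^{-2}\big(\theta^2\Psi_u^2+\theta^{-2}\Psi_v^2+|\hat\nabla\Psi|^2+\gamma s^{-2}\Psi^2\big).
$$
Then $\theta|d\Psi|_\theta+s^{-1}|X\Psi|\le C\rho Q^{1/2}$. In this proof, $C$ and the $O$-constants are absolute.

In the interior $V=2t^{-2}$, and for $u\le-v^\eta$ we have $\rho=r$ and $V=0$. In the collar, $r/\rho-1$ and $s^2V$ are $O(\theta^2)$, together with their $v\partial_v$ and $U\partial_u$ derivatives. There also $U_v=O(\eta\theta^2)$ and $\theta^2\le t_0^{\eta-1}$.

First let $H=0$. Then
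$$
-\rho^2\mathcal J(du)=2v\Psi_v^2+\tfrac U2\big(|\hat\nabla\Psi|^2+\rho^2\mathsf B\Psi^2\big),
$$
and symmetrically for $dv$. Hence $-\mathcal J(\nu)\ge\sigma Q/4$ for large $t_0$. Write $\beta=r^2/\rho^2$ and $\operatorname{div}_2(FX)=\partial_v(vF)+\partial_u(UF)$. Computing in the coordinates $(u,v,\omega)$ gives
$$
\mathcal K=r^{-2}\Big(2(X\beta)\Psi_u\Psi_v-2\beta U_v\Psi_u^2-\tfrac12\operatorname{div}_2(r^2\mathsf BX)\Psi^2\Big)-\tfrac12\operatorname{div}_2(\rho^{-2}X)|\hat\nabla\Psi|^2 .
$$
This vanishes in the interior, by homogeneity. For $u\le-v^\eta$ it equals $tr^{-3}|\hat\nabla\Psi|^2\ge0$. In the collar,
$$
X\beta=O(\theta^2),\qquad s^2\operatorname{div}_2(r^2\mathsf BX)=O(\eta\gamma+\theta^2),\qquad\rho^2\operatorname{div}_2(\rho^{-2}X)=U_u-1+O(\theta^2).
$$
Since $U_u\le1$, we get $\mathcal K\ge-C(\eta+t_0^{\eta-1}/\gamma)Q$ everywhere.

Now include $H$. Its contribution to $\mathcal J(\nu)$ is $O(\theta^{-2}[H]Q)$, by (7). For $\mathcal K$, write
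$$
X=c^aL_a+c^0\partial_t,\qquad c^a=\frac{v-U}{2t}\omega^a,\qquad c^0=\frac{v(u+U)}{2t}.
$$
The quantities $c^a$, $v\partial c^a$, $c^0/U$, $\partial c^0$, $X\rho/\rho$ and $\operatorname{div}X$ are bounded. Using
$$(\mathcal L_{cY}H)(\xi,\xi)=c(\mathcal L_YH)(\xi,\xi)-2H(dc,\xi)\xi(Y)$$
with (7) and (10), we see that $H$ contributes $O(\epsilon_2Q)$ to $\mathcal K$.

Finally, $\operatorname{div}(\mathsf A\,d\Psi)=\rho^{-1}Pf-fP\rho^{-1}$ and $|\partial^2\rho^{-1}|\le C\rho^{-1}s^{-2}$. Hence
$$
\big|(\operatorname{div}(\mathsf A\,d\Psi)-\mathsf B\Psi)X\Psi\big|\le Cs|Pf|Q^{1/2}+C(\gamma+\epsilon_2)\gamma^{-1/2}Q .
$$
Since $\eta\ll\sigma$, all errors are absorbed by choosing $\gamma$ small, then $t_0$ large, then $\epsilon_2$ small. As $Q\gtrsim\theta^2|\mathcal Df|^2$, (12) follows. ∎

For $x\in\Sigma_\tau$ with $\tau\ge T_0$, let $\mathcal O_x$ be the part of $\Sigma_\tau$ where $|r-r(x)|\le v(x)/4$. On $\mathcal O_x$, $v$ is comparable to $v(x)$. Since $\tau$ is constant there, all our weights are comparable to their values at $x$.

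**Lemma 3 (Sobolev).** At $x$ we have
$$
|f|\lesssim v^{-3/2}\sum_{|J|\le2}\|(U/y)^{j(J)}f_J\|_{L^2(\mathcal O_x)}, \tag{14}
$$
$$
E_6\lesssim\lambda^2v^{-1}U^{-1/2}\|\theta E_8\|_{L^2(\Sigma_\tau)}. \tag{15}
$$

*Proof.* By the slope bound, $\mathcal O_x$ projects onto a ball or shell whose outer radius and thickness are comparable to $v$. In the interior, the tangential coordinate derivatives are $L_a/t$. Elsewhere $r\approx v$, and $v$ times these derivatives are combinations of the rotations and of
$$\omega^aL_a+(1+\eta)(u-U)\partial_u .$$
The coefficients, and their derivatives along these fields, are bounded. So (14) is the rescaled embedding $H^2\subset L^\infty$.

For (15), apply (14) to the terms defining $E_6$ and commute. We use the following facts.

- Commuting letters, or passing from component derivatives to Lie derivatives, preserves $j$ and does not increase $k$.
- If $J$ contains a translation, $(Zf)_J$ is a sum of terms $\partial f_{J'}$ with $|J'|\le2$ and $j(J')=j(J)-1$. The extra weight is harmless because $s^{-1}U/y\le1$.
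- Lorentz fields falling on $\pi$ reproduce components of $\Pi$ with bounded coefficients, since $\mathcal L_ZZ'^\flat=[Z,Z']^\flat$.
- A translation falling on these coefficients gains $\theta^2/U$, and a second one gains $1/U$. Such terms are controlled by $\theta^2A_8$.

By (5), each of the two added letters costs at most a factor $C\lambda$. ∎

## 4. The bootstrap and the structure of the equations

Let $\epsilon_1=C_1\epsilon$, where $C_1$ is large and is chosen before $\epsilon_0$. Implicit constants below do not depend on $C_1$ or $T$. Assume that the solution is smooth on $D_T$ and that
$$
\mathcal E(E_8)\le\epsilon_1,\qquad\Phi_4\le\epsilon_1^{1/2}\frac{\theta^{-4\sigma}z^{1/2-\eta}}{vU^{1/2}}. \tag{B}
$$
On the fixed compact set $D_{T_0}$, ordinary energy estimates for $m^i\partial^\alpha(H,\phi)$, $i+|\alpha|\le8$, give existence and $\mathcal E(E_8)+\sup E_6\lesssim\epsilon$, uniformly in $m$. So (B) holds for $T=T_0$.

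By (15), throughout $D_T$,
$$
\theta^{4\sigma}A_6+A_6'\lesssim\epsilon_1\frac{\lambda^3z^{-\eta}}{vU},\qquad
\Phi_6\lesssim\epsilon_1\frac{\lambda^3z^{1/2-\eta}}{vU^{1/2}}. \tag{16}
$$
In particular, $U(A_4+\Phi_4)\lesssim\epsilon_1\theta$.

The commuted equations are
$$PH_I=\mathcal N_I-C_I,\qquad (P-(1+n)m^2)\phi_I=F_I,$$
where, summing over complementary subwords,
$$
C_I=\sum_{J\ne\emptyset}H_J^{\mu\nu}\partial_\mu\partial_\nu H_K,\qquad
F_I=\sum_{J\ne\emptyset}\big(n_Jm^2\phi_K-H_J^{\mu\nu}\partial_\mu\partial_\nu\phi_K\big).
$$
Put
$$
\Gamma=\sum_{1\le|J|\le4}\lambda_J^{-1}[H_J],\qquad\Gamma^\sharp=\sum_{5\le|J|\le8}\lambda_J^{-1}[H_J].
$$
Use (7), the chain rule for $n_J$, and $|m^2\phi_K|\le\theta|\mathcal D_m(m\phi_K)|$. For $|I|\le8$ this gives
$$
\lambda_I^{-1}|F_I|\lesssim z\big(\Gamma\Phi_{|I|}+\Gamma^\sharp\Phi_4\big). \tag{17}
$$
The last term is absent if $|I|\le4$.

**Lemma 4 (weak null structure).** Let $|I|\le N$, with $N\in\{4,8\}$, and put $\mathcal R_N=(A_4+\Phi_4)A_N+\Phi_4\Phi_N$. Then
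$$
\lambda_I^{-1}|\mathcal N_I|\lesssim A_4'A_N'+\Phi_4\Phi_N+\theta\mathcal R_N,\qquad
\lambda_I^{-1}\big([\mathcal N_I]+|\Pi\mathcal N_I|\big)\lesssim\theta\mathcal R_N .
$$

*Proof.* In each product, at most one factor carries more than four letters. Terms of degree at least three contain a factor $H_J$, and $|H_J|\le\lambda_JUA_{|J|}$. Since $U(A_4+\Phi_4)\lesssim\theta$, they are $O(\lambda_I\theta\mathcal R_N)$.

Lie differentiation preserves the contraction pattern of each quadratic term. Replace every gradient by $du\,\partial_u$. The error is $O(\lambda_I\theta\mathcal R_N)$, as is the mass term. If the two factors $du$ are contracted together, the term vanishes. If one is contracted with a factor $\partial_uH_J$, the term is $O(\lambda_I\theta\mathcal R_N)$ by (8).

What remains is $\nabla u\otimes\nabla u$, where $\nabla u=g_0^{-1}du$, times a combination of
$$
\partial_u\phi_J\cdot\partial_u\phi_K,\qquad
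(\partial_uH_J)^{\mu\nu}(\partial_uH_K)_{\mu\nu},\qquad
\operatorname{tr}\partial_uH_J\,\operatorname{tr}\partial_uH_K .
$$
Expand the last two in a null frame. Each term either contains a factor controlled by (8), or involves only components tangent to the spheres. For any tensor $B$, those components are $O(|\Pi B|+\theta|B|)$. This proves the first bound.

The second follows because $du$ is null and $|Zu|\lesssim U$. Indeed, these give $[\nabla u\otimes\nabla u]+|\Pi(\nabla u\otimes\nabla u)|\lesssim\theta$. ∎

**Lemma 5 (gauge estimates).** For $|I|\le4$,
$$
\begin{aligned}
v[H_I]&\lesssim\epsilon_1(v^\eta+y^{7\delta})&&\text{if }j(I)=0,\\
v[H_I]&\lesssim\epsilon_1\lambda_Iz^{-\eta}y^{3\delta-1}&&\text{if }j(I)\ge1 .
\end{aligned}\tag{18}
$$
In particular, (10) holds. Moreover,
$$
\|\theta^{-4\sigma}wU^{-1/2}\Gamma^\sharp\|\lesssim\epsilon_1. \tag{19}
$$

*Proof.* If $I$ contains a translation, commute it to the left. Then (8) gives
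$$\lambda_I^{-1}[H_I]\lesssim\theta z^{-1}A_{|I|-1}.$$
Since $zU\gtrsim y$, this proves the second line of (18). It also bounds the contribution of these words to (19) by $C\|E_8\|$.

Now let $j(I)=0$ and put $f=H_I\,du$. The term $\theta|H_I|$ is controlled directly by (16) in (18), and by $\|E_8\|$ in (19). For $|I|\le4$, (8) and (16) give
$$|f_u|\lesssim\epsilon_1\theta^{1/2}(v^\eta+y^{7\delta})/(vU).$$
Integrate at fixed $v,\omega$ from the initial slice, where $|f|\lesssim\epsilon v^{\eta-1}$. As $y$ is nondecreasing in $u$ and $\int\theta^{1/2}du/U\lesssim1$, we obtain (18).

For $5\le|I|\le8$, the weight $p=\theta^{-4\sigma}w/\lambda_I$ is admissible. Integrating $\partial_u(W|f|^2)$ and using (6) gives
$$
\int W|f|^2\frac{du}U\lesssim W|f|^2\big|_{t=t_0}+\int WU|f_u|^2du .
$$
Use this in $r\ge t/2$, where $v^{-1}dt\,dx\approx v\,du\,dv\,d\omega$. Integrated against $v\,dv\,d\omega$, the right side is $O(\epsilon^2+\|E_8\|^2)$, by (4) and (8). In $r\le t/2$ we have $\theta\approx1$, so $|f|\lesssim\theta|H_I|$. ∎

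In the interior put $\xi=(1,-x/t)$. The identity $\partial_a=\xi_a\partial_t+L_a/t$ gives
$$
\begin{aligned}
\partial_\mu\partial_\nu f&=\xi_\mu\xi_\nu\partial_t^2f+O\big(v^{-1}(|\partial f|+|\partial Zf|)\big),\\
\Box f&=-(s/t)^2\partial_t^2f+O\big(v^{-1}(|\partial f|+|\partial Zf|)\big).
\end{aligned}\tag{20}
$$

**Lemma 6 (second derivatives).** For $|K|\le4$,
$$
\lambda_K^{-1}|\mathcal D\partial H_K|\lesssim\epsilon_1\theta^{-18\sigma}\frac{z^{1-\eta}y^{-1/2}}{vU}.
$$

*Proof.* Outside the interior, $y=1$ and the left side is $O(zA_5)$, so (16) suffices. In the interior, Lemma 4 and (16) give
$$
|\Box H_K|\lesssim\lambda^4(A_4^2+\Phi_4^2+UA_4A_5)\lesssim\epsilon_1\theta^{-8\sigma}\lambda^{10}v^{-2}u^{-1}.
$$
By (20),
$$|\mathcal D\partial H_K|\lesssim\theta^{-2}|\Box H_K|+u^{-1}\lambda^5A_5\lesssim\epsilon_1\theta^{-18\sigma}y^{10\delta}v^{-1}u^{-2}.$$
Finally, $u\ge y$. ∎

## 5. Removing the loss at timelike infinity

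The factor $y^{3\delta}$ in (16) would prevent the energy estimates from closing. We now remove it from the quantities that couple $H$ and $\phi$.

**Proposition 7.** We have $v\Gamma\lesssim\epsilon_1z^{-\eta}$.

*Proof.* By (18) and (5), it suffices to treat interior points and words with $j(I)=0$ and $k=|I|\in\{1,\dots,4\}$.

We use two facts about the flat wave equation. First, Kirchhoff's formula shows that a free wave whose data satisfy $|f|+\langle r\rangle|\partial f|\le\langle r\rangle^{\alpha-1}$, with $\alpha>0$, is $O(v^{\alpha-1})$. Second, suppose $f$ has zero data and
$$
|\Box f|\le v^{\alpha-2}\big(\langle u\rangle^{-5/4}+\mathbf 1_{u\ge1}u^{\beta-1}\big),\qquad0<\alpha<1,\quad\beta>0 .
$$
The fundamental solution is positive, so we may compare with the radial solution. For $u\ge1$ this gives
$$
|f|\lesssim\frac{u^\beta}r\int_u^vv'^{\alpha-1}dv'\lesssim v^{\alpha-1}u^\beta. \tag{21}
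$$

Apply Lemma 4, and (8) to $\partial H_K$. Then use (B), (16) and Lemma 6:
$$
\begin{aligned}
|\Box H_I|+\theta^{-1}[\Box H_I]&\lesssim\lambda_I(A_4^2+\Phi_4^2)+\sum_{J,K}|H_J||\mathcal D\partial H_K|\\
&\lesssim\epsilon_1\theta^{-29\sigma}y^{k\delta}z^{1-2\eta}v^{-2}U^{-1}.
\end{aligned}
$$
The last expression is $O(\epsilon_1\theta^{-30\sigma}v^{-2}u^{k\delta-1})$ in the interior, and $O(\epsilon_1\theta^{-30\sigma}v^{-2}U^{2\eta-2})$ elsewhere.

Since $\operatorname{div}H_I=0$, we have $\Box(H_Ix^\flat)=(\Box H_I)x^\flat$, which is $O(v[\Box H_I])$. Subtract the free parts, and apply (21)

- to $H_I$, with $(\alpha,\beta)=(15\sigma,\ k\delta-15\sigma)$;
- to $H_Ix^\flat$, with $(\alpha,\beta)=(\frac12+15\sigma,\ \frac12+k\delta-15\sigma)$.

The free parts are $O(\epsilon v^{\eta-1})$ and $O(\epsilon v^\eta)$, by (4). So (7) gives, in the interior,
$$v[H_I]\lesssim\epsilon_1(v^\eta+u^{k\delta})\lesssim\epsilon_1\lambda^k.\qquad∎$$

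**Lemma 8 (the undifferentiated field).** In the interior, $|\phi_I|\lesssim\epsilon_1\lambda^{18}v^{-1}$ for $|I|\le6$.

*Proof.* On $D_{T_0}$ this follows from the local estimates. Let $x$ be any other interior point, and let $|I|\le8$. The gauge condition gives
$$
(\Box-m^2)\phi_I=\partial_\mu\mathcal G^\mu+m\mathcal G^4,\qquad\mathcal G^\mu=-(H\,d\phi)_I^\mu,\qquad\mathcal G^4=(n\,m\phi)_I .
$$
We have $|\mathcal G|\lesssim\lambda^8U(A_4\Phi_8+A_8\Phi_4)$. By (16), therefore, $\lambda^{-16}v|\mathcal G|\lesssim\epsilon_1E_8$.

For $0\le a\le4$, solve $(\Box-m^2)\psi^a=\mathcal G^a$ in $D_T$ with zero data. Set $\psi=\partial_\mu\psi^\mu+m\psi^4$. Estimate (11), with $H=0$ and $p=\lambda^{-16}$, gives
$$
\|\psi\|_{L^2(\mathcal O_x)}\lesssim\epsilon_1^2\theta^{-1}\lambda^{16}\lesssim\epsilon_1^2v^{1/2}\lambda^{16}.
$$

The difference $\chi=\phi_I-\psi$ solves the free Klein–Gordon equation with data $(\phi_I,\partial_t\phi_I+\mathcal G^0)$. Split these data smoothly into dyadic pieces supported where $\langle r\rangle\approx R$, and let $\chi_R$ be the corresponding solutions. Use (4), conservation of energy, the Fourier representation, and Hardy's inequality $\||\nabla|^{-1}f\|_{L^2}\le2\|rf\|_{L^2}$. They give, uniformly in $m$ and $t$,
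$$
\|\nabla\chi_R(t)\|_{L^2}\lesssim\epsilon R^{\eta-1/2},\qquad\|\chi_R(t)\|_{L^2}\lesssim\epsilon R^{\eta+1/2}.
$$
Integrating radially from infinity,
$$
r^2\int_{S^2}|\chi_R(t,r\omega)|^2d\omega\le2\|\chi_R(t)\|_{L^2}\|\nabla\chi_R(t)\|_{L^2}\lesssim\epsilon^2R^{2\eta}.
$$
Only $R\lesssim v$ contribute on $\mathcal O_x$. Hence $\|\chi\|_{L^2(\mathcal O_x)}\lesssim\epsilon v^{1/2+\eta}$.

Now apply (14), using $v^\eta+U/y\lesssim\lambda$ at $x$. ∎

Let $\mathcal I$ be the part of the interior where $y^{3\delta}\ge\theta^{-\sigma}$. Then
$$
\lambda\le y^{4\delta}\ \text{ in }\mathcal I,\qquad\lambda^3\le\theta^{-4\sigma}\ \text{ outside }\mathcal I. \tag{22}
$$

**Proposition 9.** We have $\Phi_4\lesssim\epsilon_1\theta^{-4\sigma}z^{1/2-\eta}v^{-1}U^{-1/2}$.

*Proof.* Outside $\mathcal I$ this follows from (16) and (22). In $\mathcal I$, let $\psi=\phi_I$ with $|I|\le4$, and put $k=k(I)$. By Lemma 8,
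$$M:=\sum_{|J|\le2}|\psi_J|\lesssim\epsilon_1y^{72\delta}v^{-1}.$$

Put $h=s^{-2}H(x^\flat,x^\flat)$. By (7) and (18), $|h|+|H|\lesssim\theta^{-2}[H]\lesssim\epsilon_1y^{7\delta}/u$. So (20) gives
$$P\psi=(1-h)\Box\psi+O(y^{7\delta}s^{-2}M).$$

Let a prime denote $\partial_s$ along rays from the origin. On a ray, $\theta$ is constant and $y$ is proportional to $s$. We have $\Box=-\partial_s^2-3s^{-1}\partial_s+s^{-2}\Delta_{\mathbb H^3}$, where $\Delta_{\mathbb H^3}$ is a constant-coefficient quadratic expression in the Lorentz fields. Thus $Y=v^{3/2}\psi$ satisfies
$$
Y''+qm^2Y=O\big(v^{3/2}(|F_I|+y^{7\delta}s^{-2}M)\big),\qquad q=\frac{1+n}{1-h}\approx1 .
$$
Now $s\partial_s=(s^2/t)\partial_t+t^{-1}x^aL_a$, and $s$ and $x^\flat$ are Lorentz invariant. Hence (18) gives
$$
s|q'|\lesssim\theta^{-2}\Big([H]+\sum_Z[\mathcal L_ZH]+u[\partial H]\Big)\lesssim y^{-1/2}.
$$
It follows that $\mathcal Y=(|Y'|^2+q|mY|^2)^{1/2}$ satisfies
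$$
s\mathcal Y'\lesssim y^{-1/2}\mathcal Y+v^2u^{1/2}|F_I|+\epsilon_1y^{-1/4}. \tag{23}
$$
The formula for $s\partial_s$ also shows that $\mathcal Y$ and $vu^{1/2}|\mathcal D_m\psi|$ are comparable, up to an additive error $O(vu^{-1/2}M)=O(\epsilon_1)$.

By (17), (B) and Proposition 7,
$$v^2u^{1/2}|F_I|\lesssim\epsilon_1\theta^{-4\sigma}\lambda^k.$$
If $k\ge1$, then $\int^s\lambda^k\,ds/s\lesssim\lambda^k$ along the ray. If $k=0$, only translations fall on $H$, and (18) supplies the additional integrable factor $y^{-1/2}$.

Integrate (23) from the point where the ray enters $\mathcal I\cap\{t\ge t_0\}$. There either $y^{3\delta}=\theta^{-\sigma}$ or $t=t_0$, so (16) gives $\mathcal Y\lesssim\epsilon_1\theta^{-4\sigma}\lambda^k$. Gronwall's inequality propagates this bound along the ray. ∎

## 6. Closing the energy estimates

We apply Lemma 2 for all $|I|\le8$.

**The scalar fields.** Take $p=z^{-1/2}w/\lambda_I$ in (11). By (17) and Propositions 7 and 9,
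$$
pv|F_I|\lesssim\epsilon_1\mathcal S,\qquad\mathcal S:=E_8+\theta^{-4\sigma}wU^{-1/2}\Gamma^\sharp .
$$
By (B) and (19), $\|\mathcal S\|\lesssim\epsilon_1$. Therefore
$$\mathcal E(z^{-1/2}w\Phi_8)\lesssim\epsilon+\epsilon_1^2.$$

**The metric.** We claim that
$$
wU^{1/2}v\lambda_I^{-1}\big(\theta^{4\sigma}|PH_I|+|\Pi PH_I|\big)\lesssim\epsilon_1\mathcal S. \tag{24}
$$
For the part $\mathcal N_I$ this follows from Lemma 4, because (16) and Proposition 9 give
$$
\theta^{4\sigma}vA_4'+\theta^{4\sigma}vU^{1/2}\Phi_4+\theta^{1-4\sigma}v(A_4+\Phi_4)\lesssim\epsilon_1 .
$$

For the part $C_I$, use (7). Moving $\Pi$ through one derivative costs
$$|H_J||\partial\pi||\partial H_K|\lesssim\theta[H_J]|\mathcal D\partial H_K|.$$
Hence
$$
\lambda_I^{-1}\big(\theta^{4\sigma}|C_I|+|\Pi C_I|\big)\lesssim z\Gamma(\theta^{4\sigma}A_8+A_8')+\Gamma^\sharp\Theta,
$$
where
$$
\Theta=\sum_{|K|\le3}\lambda_K^{-1}\big(\theta^{4\sigma}|\mathcal D\partial H_K|+|\mathcal D\Pi\partial H_K|\big).
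$$
Proposition 7 gives $vz\Gamma\lesssim\epsilon_1$. Also $\Theta\lesssim\epsilon_1\theta^{-4\sigma}/(vU)$. Outside $\mathcal I$ this follows from (16) and (22). In $\mathcal I$ it follows from Lemma 6, since $\theta^{-18\sigma}\le y^{54\delta}$ there. This proves (24).

Apply (12) to $H_I$ with $p=\theta^{4\sigma}w/\lambda_I$. We obtain
$$
\mathcal E(\theta^{4\sigma}wU^{1/2}A_8)\lesssim\epsilon+\epsilon_1^2. \tag{25}
$$
Next apply (12) to $\Pi H_I$ with $p=w/\lambda_I$. By (9), the additional source contributes at most $C\|\theta wU^{1/2}A_8\|$, which (25) controls. Altogether,
$$
\mathcal E(E_8)\lesssim\epsilon+\epsilon_1^2. \tag{26}
$$

## 7. Proof of Theorem 1

**Global existence.** Choose $C_1$ large and then $\epsilon_0$ small. Proposition 9 and (26) improve both inequalities in (B) by a factor of two. The quantities in (B) are continuous in $T$. By (7) and (10), the compact hypersurfaces $\Sigma_T$ are spacelike for $g$, uniformly for bounded $T$. By (16), the solution stays bounded in $C^2$. It therefore continues across $\Sigma_T$; near the edge, it agrees with the local solution from the initial slice. Hence (B) holds for all $T$.

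**Decay.** Estimates (2) follow from (16), Proposition 9 and Lemma 8. For $|\phi|$ outside the interior, integrate $|\partial_u\phi|\lesssim\epsilon v^{-1+5\delta}/U$ from the initial slice.

**Completeness.** Let $x(\varsigma)$ be an affinely parametrized future causal geodesic. Put $\zeta=g(\dot x,\cdot)$ and $\mathsf e=-\zeta_0\approx\dot t$.

Inequality (13) is pointwise and algebraic. We may therefore replace $df$ in it by $\zeta$, and $(1+n)|mf|^2$ by $-G(\zeta,\zeta)\ge0$. Then $\mathcal J=-(1+n)\mathsf e\,\dot x$. The geodesic equation $\dot{\mathsf e}=\frac12\partial_tg^{\mu\nu}\zeta_\mu\zeta_\nu$ reads $\mathcal K=-(1+n)\dot{\mathsf e}$. Thus (13) says that $W\mathsf e$ is nonincreasing.

Taking $p=\lambda^{-1}$ gives $\dot t\lesssim v^{2\delta}\lesssim t^{2\delta}$, with constants depending on the geodesic. So $(x,\dot x)$ stays in a compact set on bounded intervals of $\varsigma$, and the geodesic is future complete.

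**Convergence.** By (16) and (2), any sequence of these solutions is bounded in $C^3_{\rm loc}$. If the data and masses converge, every $C^2_{\rm loc}$ subsequential limit solves (3) with the limiting data and masses. By uniqueness, the whole sequence converges locally. The uniform decay (2) upgrades this to uniform convergence of the solutions and their first derivatives on $\mathbb R^{1+3}$. ∎
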